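\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb, amsmath, amsthm}
\usepackage[a4paper,hmargin=2.5cm,vmargin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thrm}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[prop]{Definition}
\newtheorem{rmk}[prop]{Remark}
\renewcommand{\themainthm}{\Alph{mainthm}}
\renewcommand{\refname}{Bibliography}

\newcommand{\CC}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\newcommand{\eps}{\varepsilon}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
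\newcommand{\GL}{\operatorname{GL}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Prescribed nilpotent fundamental groups]{Projective surfaces with prescribed nilpotent fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a nilpotent group whose commutator is given by $r$ independent Hermitian forms on an abelian variety with simple factors of dimension at most $e$. If these data come from a compact K\"ahler manifold, then every non-zero real combination of the forms has at least two eigenvalues of each sign. We prove a converse: if every such combination has at least $2er^44^r$ eigenvalues of each sign, then the group is the fundamental group of a smooth projective surface. In particular, the group defined by $r$ random Hermitian matrices of large size over $\Z[i]$ is K\"ahler.
\end{abstract}

\maketitle

\tableofcontents

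\section{Introduction}

The problem of deciding which nilpotent groups are K\"ahler goes back to Campana \cite{Cam} and Carlson--Toledo \cite{CT}. Its basic solved case is that of Heisenberg groups: a lattice in the real Heisenberg group of dimension $2n+1$ is K\"ahler exactly when $n\ge 4$. Recent work has concentrated on the nilpotency class, and Polevoy and Rogov \cite{PR} have shown that class $3$ occurs for smooth affine surfaces. The realisation problem itself is open already in class $2$.

Let $\Gamma$ be a finitely generated nilpotent group and put
\[
K:=\ker\bigl[\Lambda^2H^1(\Gamma,\Q)\to H^2(\Gamma,\Q)\bigr],\qquad r:=\dim K .
\]
This is the space of alternating forms on $H_1(\Gamma,\Q)$ defined by the commutator, and $r$ is the rank of $[\Gamma,\Gamma]/[\Gamma,[\Gamma,\Gamma]]$. We assume $r\geq 1$. If $\Gamma$ is the fundamental group of a smooth projective variety with Albanese variety $A$, then $K$ is a Hodge substructure of $H^2(A,\Q)$. We are concerned with the case where it has type $(1,1)$, so that $K\subseteq \NS(A)_\Q$ is a space of Hermitian forms on $\Lie A$. Define its \emph{index} as
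\[
\iota(K):=\min\{\text{number of positive eigenvalues of } h \ | \ h\in K_\R,\ h\neq 0\}.
\]
The Castelnuovo--de Franchis theorem forces $\iota(K)\ge 2$ for a nilpotent K\"ahler group, see \cite{CT,CaPi}.

We prove that once the index is large, there is no other obstruction.

\begin{mainthm}\label{A}
Let $\Gamma$ be a finitely generated nilpotent group, and $A$ an abelian variety whose simple factors have dimension at most $e$. Suppose that $H_1(\Gamma,\Q)$ can be identified with $H_1(A,\Q)$ in such a way that $K\subseteq\NS(A)_\Q$ and
\[
\iota(K)\ge 2er^44^r .
\]
Then $\Gamma$ is the fundamental group of a smooth complex projective surface.
\end{mainthm}

The bound does not depend on $b_1(\Gamma)$, and nothing is assumed about the relative position of the forms. The hypothesis therefore holds generically.

\begin{maincor}\label{B}
Fix integers $r,T\ge1$. Let $h_1,\ldots,h_r$ be chosen independently and uniformly among the Hermitian $g\times g$ matrices over $\Z[i]$ whose entries have real and imaginary parts in $[-T,T]$. Let $\Gamma$ be the central extension of $\Z[i]^g$ by $\Z^r$ with commutator forms $\operatorname{Im}h_1,\ldots,\operatorname{Im}h_r$. Then $\Gamma$ is the fundamental group of a smooth projective surface with probability tending to $1$ as $g\to\infty$.
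\end{maincor}

Theorem \ref{A} follows from a geometric statement. Call a map \emph{$k$-connected} if it is bijective on $\pi_i$ for $i<k$ and surjective on $\pi_k$. For line bundles $L_1,\dots,L_r$, denote by $P(L_1,\ldots,L_r)$ the associated principal $(\CC^\times)^r$-bundle.

\begin{mainthm}\label{C}
Let $S$ be a smooth projective variety and $A$ an abelian variety whose simple factors have dimension at most $e$. Let $L_1,\ldots,L_r$ be line bundles on $S\times A$ whose classes on $A$ span an $r$-dimensional space $K\subseteq\NS(A)_\Q$. Put $P=P(L_1,\ldots,L_r)$ and let $k\ge2$.
\begin{enumerate}
\item If $\iota(K)\ge ker^44^r$, then some smooth projective variety of dimension $k$ admits a $k$-connected morphism to a finite \'etale cover of $P$.
\item Conversely, if $S$ is a point and some compact K\"ahler manifold admits a $k$-connected holomorphic map to a finite \'etale cover of $P$, then $\iota(K)\ge k$.
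\end{enumerate}
\end{mainthm}

The projective variety is obtained by taking $2^r-1$ fibre products over projective spaces, arranged in a binary tree. Each of them trivialises the difference of two ample line bundles. The point is that the number of equations needed for this is the dimension of the varieties carrying these bundles, whatever the ranks of the Hermitian forms involved. We make the couplings between different blocks of variables pass through a base of dimension at most $k$, so that they can be absorbed into the ample bundles at a bounded cost.

Here is how these results compare with earlier ones, and what they leave open.
\begin{itemize}
\item A single fibre product over $\PP^N$ (Lemma \ref{lefschetz}) is the construction of Sommese--Van de Ven \cite{SV}, Campana \cite{Cam} and Carlson--Toledo \cite{CT}; see \cite[Section 4.2]{Cl} for a review. It needs an orthogonal splitting of the form into a positive and a negative part. A general triple of Hermitian forms has no common orthogonal splitting at all. The relative and iterated construction of Section \ref{main sec} is what deals with this.
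\item Part (2) of Theorem \ref{C} is the usual positivity argument, as in \cite{CT,CaPi}. Together with part (1), it shows that for $S$ a point the index determines the best possible connectivity up to a factor depending only on $r$ and $e$.
\item For large $g$, the $r$-tuples of Hermitian $g\times g$ matrices of large index form a non-empty open set, in which the tuples defined over $\Q(i)$ are dense. So the commutator forms of K\"ahler groups are Zariski dense among all $r$-tuples of Hermitian forms.
\item Groups of class at least $3$, such as the one in \cite{PR}, lie outside the range of Theorem \ref{A} (Proposition \ref{two step}). In Theorem \ref{C}, on the other hand, there is no restriction on $\pi_1(S)$.
\item We do not obtain a classification of all nilpotent K\"ahler groups. Theorem \ref{A} says nothing when $K$ has a $(2,0)$-part, when $A$ is simple, or when the index lies between $2$ and our bound, which we have not tried to optimise.
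\end{itemize}

Section \ref{prelim sec} contains four independent tools. In subsection \ref{group prep} we reduce Theorem \ref{A} to a question about rational Maltsev Lie algebras. Subsection \ref{lefschetz prep} treats a single fibre product. In subsection \ref{ample prep} we find complete intersections on which degenerate real classes become ample. Subsection \ref{elim prep} contains the combinatorics of the tree.

The construction occupies Section \ref{main sec}. In subsection \ref{tree subsec} we build the tree of fibre products, and in subsection \ref{orth subsec} we find the abelian subvarieties that serve as its leaves. Theorem \ref{C} is proved in subsection \ref{model subsec}, and Theorem \ref{A} and Corollary \ref{B} in subsection \ref{last subsec}.

\section{Technical preliminaries}\label{prelim sec}

We work over $\CC$. Smooth varieties, manifolds and covers are assumed to be connected. A group is \emph{projective} if it is the fundamental group of a smooth projective variety, or equivalently, of a smooth projective surface.

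For a lattice $G$ with a homomorphism $G\to\Pic(Y)$, we write $P(G)\to Y$ for the corresponding principal $\Hom(G,\CC^\times)$-bundle. If $G'\subseteq G$ has finite index, then $P(G)\to P(G')$ is a finite \'etale cover. We use freely that $k$-connected maps are stable under composition and under pull-back along fibrations.

\subsection{Preliminaries from group theory}\label{group prep}

Let $\Gamma$, $K$ and $r$ be as in the introduction, and let $V:=H_1(\Gamma,\Q)$. Let $\mathfrak n$ be the rational Maltsev Lie algebra of $\Gamma$ and $\bigoplus_{i\ge1}\mathfrak n_i$ the graded Lie algebra of its lower central series. Then $\mathfrak n_1=V$, and the dual of the bracket identifies $\mathfrak n_2^*$ with $K$.

\begin{prop}\label{two step}
If every non-zero form in $K$ has rank greater than $2r$, then $\mathfrak n$ is the $2$-step nilpotent Lie algebra $V\oplus K^*$.
\end{prop}
\begin{proof}
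Let $\lambda\in\mathfrak n_3^*$. For $x\in V$ the form $\kappa_x(y,z):=\lambda([x,[y,z]])$ belongs to $K$. The kernel $V_0$ of $x\mapsto\kappa_x$ has codimension at most $r$. By the Jacobi identity every $\kappa_x$ vanishes on $V_0\times V_0$, so its rank is at most $2r$. Hence all $\kappa_x$ are zero, and $\lambda=0$.
\end{proof}

\begin{prop}\label{commensurable}
Suppose that $\mathfrak n=V\oplus K^*$, and that $\mathfrak n$ is also the Maltsev Lie algebra of a torsion-free nilpotent projective group $\Gamma'$. Then $\Gamma$ is projective.
\end{prop}
\begin{proof}
Let $\overline\Gamma$ be the quotient of $\Gamma$ by its finite torsion subgroup. View $\overline\Gamma$ and $\Gamma'$ as subgroups of $\exp\mathfrak n$. The set $\log\Gamma'$ contains a lattice of $\mathfrak n$. So for a sufficiently divisible integer $t$, the automorphism $(v,z)\mapsto(tv,t^2z)$ sends a finite generating set of $\overline\Gamma$ into $\Gamma'$. Thus $\overline\Gamma$ embeds in $\Gamma'$.

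Since $\Gamma$ is residually finite, its torsion subgroup injects into a finite quotient $\Phi$ of $\Gamma$. Then $\Gamma$ embeds in $\Gamma'\times\Phi$, with finite index because the Hirsch lengths agree. Finite groups are projective \cite{Serre}, and projectivity passes to products and to finite index subgroups.
\end{proof}

\subsection{A Lefschetz lemma}\label{lefschetz prep}

We use the theorem of Goresky and MacPherson in the following form.

\begin{thrm}[{\cite[Part II, Section 1.1]{GM}}]\label{GM thrm}
Let $M$ be a smooth variety and $\varphi\colon M\to\PP^m$ a morphism, not necessarily proper, with fibres of dimension at most $\rho$. For a general linear subspace $H$ of codimension $c$, the inclusion $\varphi^{-1}(H)\to M$ is $(\dim M-c-\rho)$-connected.
\end{thrm}

The connectivity given in \emph{loc.\ cit.} is
\[
\dim M-1-\sup_j\bigl(2j-\dim M+\phi(j)+\min(\phi(j),c-1)\bigr),
\]
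where $\phi(j)$ is the dimension of the set of points outside $H$ with $j$-dimensional fibre. Since $j+\phi(j)\le\dim M$ and $j\le\rho$, this is at least $\dim M-c-\rho$.

Let $F=(f_+,f_-)\colon W\to\PP^N\times\PP^N$ be a morphism. For $\gamma\in\GL_{N+1}(\CC)$, denote by $W_\gamma\subseteq W$ the closed subscheme $\{f_+=\gamma f_-\}$.

\begin{lemma}\label{lefschetz}
Suppose that $W$ is smooth and projective, that the fibres of $F$ have dimension at most $\rho$, and that $d:=\dim W-N-\rho\ge1$. Then for general $\gamma$ the scheme $W_\gamma$ is smooth and connected of codimension $N$, and its inclusion lifts to a $d$-connected morphism $W_\gamma\to P(F^*\mathcal O(1,-1))$.
\end{lemma}
\begin{proof}
Let $U\subset\PP^{2N+1}$ be the set of points $[x:y]$ with $x,y\in\CC^{N+1}\setminus\{0\}$. The projection $U\to\PP^N\times\PP^N$ is the $\CC^\times$-bundle of $\mathcal O(1,-1)$. Hence $M:=P(F^*\mathcal O(1,-1))$ comes with a morphism $\varphi\colon M\to U$ whose fibres have dimension at most $\rho$.

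A general linear subspace of codimension $N+1$ has the form $H_\gamma=\{x=\gamma y\}$. It lies in $U$ and projects isomorphically onto the graph of $\gamma$, so $\varphi^{-1}(H_\gamma)\simeq W_\gamma$. Now apply Bertini's theorem and Theorem \ref{GM thrm}.
\end{proof}

To iterate the lemma over a base, we need to control all fibres at once.

\begin{lemma}\label{fibres}
Let $W\to S$ be a morphism of projective schemes with fibres of dimension at most $\delta$. Suppose that $F$ is finite and $\delta-N\ge\dim S$. Then for general $\gamma$, all fibres of $W_\gamma\to S$ have dimension at most $\delta-N$.
\end{lemma}
\begin{proof}
Define $M$ and $\varphi$ as in the previous proof. Now $\varphi$ is quasi-finite and the fibres of $M\to S$ have dimension at most $\delta+1$. Cut $M$ by $N+1$ hyperplanes, one at a time. Suppose that before some cut all fibres have dimension at most $c$, where $c\ge\delta+1-N>\dim S$. The hyperplanes containing the image of a given $c$-dimensional component of a fibre form a linear space of codimension at least $c+1$. So the constructible set of hyperplanes containing such a component over some point of $S$ has codimension at least $c+1-\dim S>0$. A general hyperplane therefore lowers the bound to $c-1$.
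\end{proof}

\subsection{An ampleness lemma}\label{ample prep}

\begin{lemma}\label{ample}
Let $B$ be an abelian variety and $T\subset\Lie B$ a complex subspace of codimension at least $n\ge1$. There is a smooth $n$-dimensional complete intersection $Z\subseteq B$ of ample divisors such that every semipositive $\theta\in\NS(B)_\R$ with kernel $T$ is ample on $Z$.
\end{lemma}
\begin{proof}
Choose a linear surjection $\pi\colon\Lie B\to\CC^n$ vanishing on $T$. It is defined locally on $B$, up to translations. We construct smooth complete intersections $Z_m$ of dimension $m=\dim B,\ldots,n$, starting from $B$, such that all local fibres of $\pi|_{Z_m}$ have dimension at most $m-n$.

Suppose that $Z_m$ is constructed and $m>n$. Let $H$ be very ample and $E:=H^0(B,H^m)$. Consider the set $\Sigma$ of pairs $(z,\sigma)\in Z_m\times E$ such that $\sigma(z)=0$ and the fibre of $\pi$ on $Z_m\cap\{\sigma=0\}$ has dimension $m-n$ at $z$. It is analytic, by semicontinuity of fibre dimension. If $(z,\sigma)\in\Sigma$, then $\sigma$ vanishes on one of the finitely many positive-dimensional branches at $z$ of the fibre of $\pi|_{Z_m}$. This imposes at least $m+1$ linear conditions on $\sigma$, since $E$ separates any $m+1$ points. Hence $\dim\Sigma<\dim E$, and the image of $\Sigma$ in $E$ has measure zero. A section outside this image with smooth zero locus on $Z_m$ defines $Z_{m-1}$.

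On $Z:=Z_n$ the local fibres of $\pi$ are discrete. So $\pi$ is an immersion at a general point of any irreducible subvariety $Z'\subseteq Z$. At such a point the tangent space of $Z'$ meets $T$ trivially, and $\theta$ is positive definite on it. Thus $\int_{Z'}\theta^{\dim Z'}>0$ for every $Z'$. By the Nakai--Moishezon criterion for real classes, due to Campana and Peternell \cite{CaPe}, this means that $\theta|_Z$ is ample.
\end{proof}

\subsection{An elimination lemma}\label{elim prep}

Consider the binary tree of words of length at most $r$ in the letters $+$ and $-$. The \emph{level} $\ell(\nu)$ of a word $\nu$ is $r$ minus its length. Words of level $0$ are called \emph{leaves} and are always denoted by $\eps$. The other words are called \emph{nodes}. We write $\mu\preceq\nu$ if $\mu$ begins with $\nu$. A node $\nu$ has two children, $\nu+$ and $\nu-$.

\begin{lemma}\label{elimination}
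Let $K$ be a $\Q$-vector space of dimension $r$, and let $n\ge1$. Let $(q_a)_{a\in I}$ be a finite family in $K_\R^*$ such that every non-zero $h\in K_\R$ is positive on at least $4^rn/2$ of its members. Then there exist
\begin{itemize}
\item a basis $h_1,\ldots,h_r$ of $K$,
\item pairwise disjoint $n$-element subsets $I_\eps\subset I$, indexed by the leaves,
\item integers $t_{\nu\mu}$, indexed by pairs of nodes $\mu\preceq\nu$, with $t_{\nu\nu}>0$,
\end{itemize}
with the following property. For every node $\nu$ and every leaf $\eps\preceq\nu$, the element
\begin{equation}\label{h}
h_{\nu\eps}:=\sum_{\eps\prec\mu\preceq\nu}t_{\nu\mu}\,h_{\ell(\mu)}
\end{equation}
is positive on all $q_a$ with $a\in I_\eps$ if $\eps\preceq\nu+$, and negative on all of them if $\eps\preceq\nu-$.
\end{lemma}
\begin{proof}
The argument is a form of Fourier--Motzkin elimination.

\smallskip
\textbf{Step 1. Blocks.} We define the $h_j$, together with \emph{$j$-blocks} and their \emph{rays}, by induction on $j$. A $0$-block of width $w$ is a $w$-element subset of $I$, and its rays are the corresponding vectors $q_a$. We say that $h$ is positive (non-negative, and so on) on a block if it is so on all its rays.

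There are finitely many $(j-1)$-blocks. Choose $h_j\in K$, independent of $h_1,\ldots,h_{j-1}$, that vanishes on none of their non-zero rays. A $j$-block of width $w$ is a pair $\beta=(\beta^+,\beta^-)$ of $(j-1)$-blocks of width $w$, having no index in common, such that $\pm h_j$ is positive on $\beta^\pm$. Its rays are the vectors
\[
\frac{x}{h_j(x)}-\frac{y}{h_j(y)},\qquad x\text{ a ray of }\beta^+,\quad y\text{ a ray of }\beta^- .
\]
Placing $-t$ between the numbers $h(y)/h_j(y)$ and the numbers $h(x)/h_j(x)$, one sees that
\begin{equation}\label{FM}
h\text{ is positive on }\beta\iff h+th_j\text{ is positive on }\beta^+\text{ and }\beta^-\text{ for some }t\in\R .
\end{equation}
The same holds with ``non-negative'' in place of ``positive''.

A $j$-block of width $2w$ consists of $2^j$ disjoint subsets of $I$. Keeping $w$ elements of each gives a block of width $w$, which we call a \emph{half}. Its rays are among the rays of the original block. Any two $j$-blocks of width $2w$ have halves with no index in common. Indeed, each index lies in at most two of the subsets involved, so any $m$ of these subsets cover at least $mw$ indices, and Hall's marriage theorem applies.

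\smallskip
\textbf{Step 2. Halving.} We claim that for every $h\in K_\R$, every $j$-block $\beta$ of even width has a half on which $h$ is non-negative or non-positive. This is clear for $j=0$. For $j>0$, the set of $t$ such that $h+th_j$ is non-negative on some half of $\beta^+$ is an interval $[a,\infty)$. The analogous set for $\beta^-$ is an interval $(-\infty,b]$. If $a\le b$, then $h$ is non-negative on a half of $\beta$ by (\ref{FM}). Otherwise take $b<t<a$. By induction, $h+th_j$ is non-positive on a half of $\beta^+$ and on a half of $\beta^-$. So $h$ is non-positive on a half of $\beta$.

\smallskip
\textbf{Step 3. Existence of blocks.} Let $j<r$ and $4^jw\le4^rn/2$. We claim that every $h\in K_\R$ outside the real span of $h_1,\ldots,h_j$ is positive on some $j$-block of width $w$. For $j=0$ this is the hypothesis.

Let $j>0$. Denote by $T^\pm$ the set of $t\in\R$ for which there is a $(j-1)$-block of width $2w$ on which both $h+th_j$ and $\pm h_j$ are positive. For every $t$, induction gives a $(j-1)$-block of width $4w$ on which $h+th_j$ is positive. Its rays are non-zero, so by Step 2 and the choice of $h_j$ it has a half on which $h_j$ is positive or negative. Hence $T^+\cup T^-=\R$. Both sets are open, $T^+$ is bounded below and $T^-$ is bounded above. So they have a common point $t$. Take halves of the two corresponding blocks with no index in common. They form a $j$-block of width $w$, and $h$ is positive on it by (\ref{FM}).

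\smallskip
\textbf{Step 4. Conclusion.} Apply Step 3 to $h=h_r$ and to $h=-h_r$, with $j=r-1$ and $w=2n$. Passing to halves with no index in common, we get an $r$-block of width $n$. It consists of an $\ell(\nu)$-block $\beta_\nu$ for every word $\nu$, with $\beta_\nu=(\beta_{\nu+},\beta_{\nu-})$ at each node. Put $I_\eps:=\beta_\eps$. The element $\pm h_{\ell(\nu)}$ is positive on $\beta_{\nu\pm}$. Applying (\ref{FM}) repeatedly, down to the leaves, gives real numbers $t_{\nu\mu}$ with $t_{\nu\nu}=1$ that satisfy the required inequalities. These inequalities are strict, so we can make the $t_{\nu\mu}$ rational and clear denominators.
\end{proof}

\section{The construction}\label{main sec}

\subsection{The tree of fibre products}\label{tree subsec}

From now on $k\ge2$ and $n:=rk$. The tree is the one from subsection \ref{elim prep}.

\begin{prop}\label{tree prop}
Let $S$ and $Z_\eps$ be smooth projective varieties, with $\dim Z_\eps=n$ for every leaf $\eps$. Put $Y:=S\times\prod_\eps Z_\eps$. Let $G\to\Pic(Y)$ be a homomorphism from a lattice, and let $\lambda_\nu\in G$ be elements, indexed by the nodes, that form a basis of $G_\Q$. Suppose that the image of $\lambda_\nu$ has the form
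\[
\Lambda_\nu=\bigotimes_{\eps\preceq\nu}\Lambda_{\nu\eps},\qquad\Lambda_{\nu\eps}\in\Pic(S\times Z_\eps),
\]
where $\Lambda_{\nu\eps}^{\pm1}$ is relatively ample over $S$ for $\eps\preceq\nu\pm$. Then for every direct summand $G_0\subseteq G$ there is a smooth projective variety of dimension $k$ with a $k$-connected morphism to $P(G_0)$.
\end{prop}
\begin{proof}
\textbf{Step 1. Reduction to $G_0=G$ and $\dim S\le k$.} Write $G=G_0\oplus\Z^m$. Replace $S$ by $S\times(\PP^k)^m$, and twist the image of the $i$-th generator of $\Z^m$ by the bundle $\mathcal O(1)$ of the $i$-th factor. The hypothesis still holds, since a line bundle on the base can be included in any of the $\Lambda_{\nu\eps}$. The new $P(G)$ is a fibre bundle over the old $P(G_0)$ with fibre $(\CC^{k+1}\setminus\{0\})^m$, so the projection is $k$-connected. We may therefore assume that $G_0=G$.

If $\dim S>k$, replace $S$ by a general $k$-dimensional complete intersection of very ample divisors. Its inclusion is $k$-connected, and $P(G)\to S$ is a fibration. So we may also assume that $s:=\dim S\le k$. Put
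\[
d_j:=n-js,\qquad\text{so that}\quad d_j\ge k\ge s\quad\text{for }j<r .
\]

\smallskip
\textbf{Step 2. The inductive statement.} For every word $\nu$ we construct a closed subscheme
\[
Y_\nu\subseteq S\times\prod_{\eps\preceq\nu}Z_\eps ,
\]
starting from $Y_\eps=S\times Z_\eps$. The nodes are treated one at a time, in order of increasing level. At any moment, let $\mathcal F$ be the set of maximal words for which $Y_\nu$ has been constructed. Let $W\subseteq Y$ be the fibre product over $S$ of the schemes $Y_\mu$, $\mu\in\mathcal F$. We maintain the following properties:
\begin{enumerate}
\item[(a)] if $Y_\mu$ is constructed and $\ell(\mu)<r$, then all fibres of $Y_\mu\to S$ have dimension at most $d_{\ell(\mu)}$;
\item[(b)] $W$ is smooth and connected, of dimension $s+\sum_{\mu\in\mathcal F}d_{\ell(\mu)}$;
\item[(c)] the inclusion $W\to Y$ lifts to a $k$-connected morphism from $W$ to the torus bundle of the line bundles $\Lambda_\mu^{a_\mu}$, where $\mu$ runs over the nodes already treated and the $a_\mu$ are positive integers.
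\end{enumerate}
They hold at the start, when $W=Y$.

\smallskip
\textbf{Step 3. Treating a node.} Let $\nu$ be the next node. Put $j:=\ell(\nu)$, $d:=d_{j-1}$ and $N:=d+s$. For a sufficiently ample line bundle $H$ on $S$, the bundles
\[
M_\pm:=H\otimes\bigotimes_{\eps\preceq\nu\pm}\Lambda_{\nu\eps}^{\pm1}
\]
are ample on $Y_{\nu\pm}$. Choose $a_\nu>0$ so that both $M_\pm^{a_\nu}$ are very ample. By (a) we have $\dim Y_{\nu\pm}\le N$. So $N+1$ general sections define finite morphisms
\[
f_\pm\colon Y_{\nu\pm}\to\PP^N,\qquad f_\pm^*\mathcal O(1)=M_\pm^{a_\nu}.
\]
For a general $\gamma\in\GL_{N+1}(\CC)$, set
\[
Y_\nu:=\{f_+=\gamma f_-\}\subseteq Y_{\nu+}\times_SY_{\nu-}.
\]

If $j<r$, then $2d-N=d_j\ge s$. So Lemma \ref{fibres}, applied to $Y_{\nu+}\times_SY_{\nu-}$ with $\delta=2d$, gives (a) for $Y_\nu$.

Now regard $F=(f_+,f_-)$ as a morphism on $W$. The new fibre product is $W_\gamma$, and $F^*\mathcal O(1,-1)=\Lambda_\nu^{a_\nu}|_W$. On a fibre of $F$, the components in $Y_{\nu+}$ and $Y_{\nu-}$ take finitely many values, and hence so does the point of $S$. By (a) and (b), the fibres of $F$ have dimension at most
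\[
\rho:=\sum_{\mu\in\mathcal F\setminus\{\nu+,\,\nu-\}}d_{\ell(\mu)}=\dim W-s-2d .
\]
Thus $\dim W-N-\rho=d\ge k$, and Lemma \ref{lefschetz} applies. It shows that $W_\gamma$ is smooth and connected of dimension $s+\rho+d_j$, which is (b). It also gives a $k$-connected lift $W_\gamma\to P(\Lambda_\nu^{a_\nu}|_W)$. Composing it with the pull-back of the old map (c) along the $\CC^\times$-bundle of $\Lambda_\nu^{a_\nu}$, we get the new map (c).

\smallskip
\textbf{Step 4. Conclusion.} When all nodes have been treated, we have a $k$-connected morphism $W\to P(G')$. Here $G'\subseteq G$ is the finite index subgroup generated by the $a_\nu\lambda_\nu$. Then $X:=W\times_{P(G')}P(G)$ is a finite \'etale cover of $W$, and $X\to P(G)$ is $k$-connected. Finally, $\dim X=n-(r-1)s\ge k$, and general hyperplane sections bring the dimension down to $k$.
\end{proof}

\subsection{Orthogonal subvarieties}\label{orth subsec}

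Let $A$, $K$ and $e$ be as in Theorem \ref{C}. Two abelian subvarieties of $A$ are \emph{orthogonal} if their Lie algebras are orthogonal for every form in $K$. For an abelian variety $B$, the algebra $\End(B)_\R$ acts $\CC$-linearly on $\Lie B$, and it acts on $\NS(B)_\R$ by pull-back.

\begin{df}
A \emph{probe} consists of a simple abelian subvariety $B\subseteq A$, an element $p\in\End(B)_\R$, a non-zero semipositive class $\theta\in\NS(B)_\R$ and a non-zero $q\in K_\R^*$ such that
\[
p^*(h|_B)=q(h)\,\theta\qquad\text{for all }h\in K_\R .
\]
We call $q$ the \emph{vector} of the probe. Two probes are orthogonal if their subvarieties are.
\end{df}

If $B$ is an elliptic curve, one can take $p=1$ and $q(h)=\deg h|_B$.

\begin{prop}\label{probe prop}
If $h\in K_\R$ has a positive eigenvalue on an abelian subvariety $A'\subseteq A$, then there is a probe with $B\subseteq A'$ and $q(h)>0$.
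\end{prop}
\begin{proof}
Distinct isotypic components of $A'$ are orthogonal. So there is a homomorphism $B_0^m\to A'$ with finite kernel, where $B_0$ is simple, such that $h$ has a positive eigenvalue on $B_0^m$.

By Albert's classification \cite[\S21]{Mum}, $\End(B_0)_\R$ with its Rosati involution is a product of matrix algebras $M_d(\FF)$, $\FF\in\{\R,\CC,\mathbb H\}$, with conjugate transposition $\dagger$. Accordingly, $\Hom(B_0,B_0^m)_\R$ is a product of spaces of $md\times d$ matrices, and $\NS(B_0^m)_\R$ is a product of spaces of Hermitian $md\times md$ matrices. Semipositive classes correspond to positive semidefinite matrices, and pull-back is given by $\psi^*h=\psi^\dagger h\psi$.

In one of the factors there is a column $v\in\FF^{md}$ with $v^\dagger hv>0$. Rational homomorphisms are dense in real ones. So, after perturbing and rescaling $v$, we may assume that it is the first column, in this factor, of a homomorphism $\psi\colon B_0\to B_0^m$. Let $p$ be the matrix unit $E_{11}$ of the same factor of $\End(B_0)_\R$. For every $h'\in K_\R$ we have
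\[
p^*\psi^*h'=(v^\dagger h'v)\,E_{11}.
\]
Put $q(h'):=v^\dagger h'v$ and $\theta:=E_{11}$, and let $B$ be the image of $\psi(B_0)$ in $A'$. Transporting $p$ and $\theta$ along the isogeny $B_0\to B$ gives the probe.
\end{proof}

We need B\'ar\'any's colourful Carath\'eodory theorem \cite{Bar}, in its version for cones. It states that if a vector lies in the convex cone spanned by each of $r$ non-empty sets $Q_1,\ldots,Q_r\subset\R^r$, then it lies in the convex cone spanned by some $q_1\in Q_1,\ldots,q_r\in Q_r$.

\begin{prop}\label{supply prop}
Let $D\ge1$ be an integer and suppose that $\iota(K)\ge2er^3D$. Then there is a finite family of pairwise orthogonal probes such that every non-zero $h\in K_\R$ is positive on at least $D$ of their vectors.
\end{prop}
\begin{proof}
Suppose we are given $m<2r^2D$ probes. A basis of $K$ consisting of integral classes defines $r$ homomorphisms from $A$ to the dual of each of their subvarieties. Let $A'$ be the identity component of the common kernel. It is orthogonal to the given probes and has codimension at most $mre<\iota(K)$. So every non-zero $h\in K_\R$ has a positive eigenvalue on $A'$. By Proposition \ref{probe prop}, the vectors of the probes in $A'$ are contained in no closed half-space, and hence span $K_\R^*$ as a convex cone. By Carath\'eodory's theorem, every vector of $K_\R^*$ lies in the cone spanned by at most $r$ of them.

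Fix vectors $u_0,\ldots,u_r$ that span $K_\R^*$ and have sum zero. We perform $(r+1)D$ rounds, using each $u_i$ as the target in $D$ of them. In a round with target $u$, choose successively $r$ sets of at most $r$ probes each, so that the vectors of each set span a cone containing $u$. Take each set orthogonal to the earlier sets of this round and to all probes kept from earlier rounds. By B\'ar\'any's theorem we can keep one probe from each set, so that $u$ lies in the cone spanned by the $r$ vectors kept. These choices are possible because the number of probes to which we ever require orthogonality is at most
\[
r\bigl((r+1)D-1\bigr)+r(r-1)<2r^2D .
\]

The probes kept are pairwise orthogonal. A non-zero $h$ is positive on some $u_i$, and therefore on a vector kept in each of the $D$ rounds with target $u_i$.
\end{proof}

\begin{rmk}
This is the only place where $e$ enters. The hypothesis of Theorem \ref{C}(1) can thus be replaced by a weaker one: no non-zero $h\in K_\R$ is semidefinite on an abelian subvariety $A'$ for which $A/A'$ has fewer than $kr^44^r$ simple factors, counted with multiplicity.
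\end{rmk}

\subsection{$P$ has a projective model}\label{model subsec}

\begin{proof}[Proof of Theorem \ref{C}(1)]
\textbf{Step 1. The leaves.} Put $D:=4^rn/2$, so that $2er^3D=k\cdot er^44^r$. Let $(B_a,p_a,\theta_a,q_a)_{a\in I}$ be the probes given by Proposition \ref{supply prop}. Apply Lemma \ref{elimination} to their vectors, obtaining $h_j$, $I_\eps$ and $t_{\nu\mu}$.

After multiplication by a common positive integer, the $h_j$ are the classes on $A$ of line bundles $L'_j$ that are products of powers of the $L_i$. The map $P\to P(L_1',\ldots,L_r')$ is a finite \'etale cover, and the conclusion of the theorem passes to such covers by pull-back. So we may assume that $h_j=c_1(L_j)|_A$.

Put $B_\eps:=\prod_{a\in I_\eps}B_a$. The sum map $\prod_\eps B_\eps\to A$ has finite kernel. Indeed, suppose that $\sum v_a=0$ with $v_a\in\Lie B_a$. For a given $a$, choose $h\in K$ with $q_a(h)\ne0$. Then $h|_{B_a}$ is a non-zero rational class on a simple abelian variety, so it is non-degenerate. By orthogonality $h(v_a,\cdot)$ vanishes on $\Lie B_a$, and so $v_a=0$. Let $A_0\subseteq A$ be an abelian subvariety complementary to the image of the sum map.

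\smallskip
\textbf{Step 2. Ampleness.} Let $p_\eps:=(p_a)_{a\in I_\eps}\in\End(B_\eps)_\R$. By orthogonality,
\[
p_\eps^*h=\sum_{a\in I_\eps}q_a(h)\,\theta_a\qquad\text{for }h\in K_\R .
\]
The kernel $T$ of $\sum_{a\in I_\eps}\theta_a$ has codimension at least $n$ in $\Lie B_\eps$. Let $Z_\eps\subseteq B_\eps$ be given by Lemma \ref{ample}. For $\eps\preceq\nu\pm$, the class $\pm p_\eps^*h_{\nu\eps}$ is semipositive with kernel $T$, and hence ample on $Z_\eps$.

Ampleness is an open condition, and the invertible elements of $\End(B_\eps)_\Q$ are dense in $\End(B_\eps)_\R$. Approximating $p_\eps$ and clearing denominators, we find an isogeny $\alpha_\eps\colon B_\eps\to B_\eps$ such that
\begin{equation}\label{ampleness}
\pm\,\alpha_\eps^*h_{\nu\eps}\ \text{ is ample on } Z_\eps\ \text{ whenever }\ \eps\preceq\nu\pm .
\end{equation}

\smallskip
\textbf{Step 3. The line bundles.} Put $S':=S\times A_0$ and consider the finite \'etale cover
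\[
S'\times\prod_\eps B_\eps\to S\times A,\qquad\bigl(x,a_0,(b_\eps)\bigr)\mapsto\Bigl(x,\ a_0+\sum_\eps\alpha_\eps(b_\eps)\Bigr).
\]
Let $P'$ be the pull-back of $P$. By the theorem of the cube, the pull-back of $L_j$ is a product of line bundles coming from the varieties $S'\times B_\eps$ and $B_\eps\times B_{\eps'}$. Since $B_\eps$ and $B_{\eps'}$ are orthogonal, the bundles of the second kind are exterior products. So the pull-back of $L_j$ can be written as
\[
\bigotimes_\eps L_{j\eps},\qquad L_{j\eps}\in\Pic(S'\times B_\eps),
\]
and the class of $L_{j\eps}$ on $B_\eps$ is $\alpha_\eps^*h_j$.

Let $G$ be the lattice with basis $(g_\mu)$ indexed by the nodes. Map it to the Picard group of $Y=S'\times\prod_\eps Z_\eps$ by
\[
g_\mu\longmapsto\bigotimes_{\eps\preceq\mu}L_{\ell(\mu)\eps}.
\]
The element $\sum_{\ell(\mu)=j}g_\mu$ goes to the pull-back of $L_j$. These $r$ elements span a direct summand $G_0$ of $G$, and $P(G_0)=P'|_Y$.

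The elements $\lambda_\nu:=\sum_{\mu\preceq\nu}t_{\nu\mu}g_\mu$ form a basis of $G_\Q$, since the matrix $(t_{\nu\mu})$ is triangular with non-zero diagonal. The image of $\lambda_\nu$ is $\bigotimes_{\eps\preceq\nu}\Lambda_{\nu\eps}$, where
\[
\Lambda_{\nu\eps}:=\bigotimes_{\eps\prec\mu\preceq\nu}L_{\ell(\mu)\eps}^{\,t_{\nu\mu}} .
\]
By (\ref{h}), the class of $\Lambda_{\nu\eps}$ on $Z_\eps$ is $\alpha_\eps^*h_{\nu\eps}$. So (\ref{ampleness}) is exactly the hypothesis of Proposition \ref{tree prop}, with base $S'$. We obtain a smooth projective variety $X$ of dimension $k$ and a $k$-connected morphism $X\to P'|_Y$.

Finally, the inclusions $Z_\eps\to B_\eps$ are $n$-connected by the Lefschetz hyperplane theorem, and $n\ge k$. Hence $X\to P'$ is $k$-connected.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}(2)]
Let $X\to P'$ be a $k$-connected holomorphic map from a compact K\"ahler manifold to a finite \'etale cover of $P$. Then $H^i(P,\CC)\to H^i(X,\CC)$ is injective for $i\le k$. The cohomology of $P$ is computed by the complex $H^*(A)\otimes\Lambda(y_1,\ldots,y_r)$ with $dy_j=c_1(L_j)$. So the kernel of $H^*(A)\to H^*(P)$ is the ideal generated by $K$, and this ideal contains no non-zero holomorphic form. It follows that a non-zero holomorphic form on $A$ of degree at most $k$ has non-zero pull-back to $X$.

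Suppose that some non-zero $h\in K_\R$ has exactly $b<k$ positive eigenvalues. Write $h=\omega_+-\omega_-$, where
\[
\omega_+=\sqrt{-1}\sum_{a=1}^{b}\xi_a\wedge\overline{\xi_a},\qquad
\omega_-=\sqrt{-1}\sum_{a=1}^{c}\eta_a\wedge\overline{\eta_a}
\]
and the $\xi_a,\eta_a$ are linearly independent holomorphic $1$-forms on $A$. On $X$ we have $[\omega_+]=[\omega_-]$. If $c=0$, then $[\omega_+]=0$ on $X$. If $c>0$, then $[\omega_-\wedge\omega_+^b]=[\omega_+^{b+1}]=0$ on $X$. Integrating against a power of the K\"ahler form, we find that $\xi_1$ vanishes on $X$ in the first case, and that $\eta_1\wedge\xi_1\wedge\ldots\wedge\xi_b$ vanishes on $X$ in the second. Both conclusions contradict the previous paragraph.
\end{proof}

\subsection{$\Gamma$ is projective}\label{last subsec}

\begin{proof}[Proof of Theorem \ref{A}]
Every non-zero alternating form in $K$ has rank at least $4\iota(K)>2r$. By Proposition \ref{two step}, the Maltsev Lie algebra of $\Gamma$ is $V\oplus K^*$.

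Choose line bundles $L_1,\ldots,L_r$ on $A$ whose classes form a basis of $K$, and let $P=P(L_1,\ldots,L_r)$. Then $\pi_1(P)$ is the central extension of $\pi_1(A)$ by $\Z^r$ with classes $c_1(L_j)$. It is torsion-free, and its Maltsev Lie algebra is again $V\oplus K^*$. By Theorem \ref{C}(1), with $S$ a point and $k=2$, a finite index subgroup of $\pi_1(P)$ is projective. By Proposition \ref{commensurable}, so is $\Gamma$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{B}]
Take $A=(\CC/\Z[i])^g$, so that $e=1$. All constants below depend only on $r$ and $T$. The entries of the $h_j$ on and above the diagonal are bounded, independent and centred. Hence the expectation of $\tr h_j^4$ is $O(g^3)$. By the inequalities of Markov and Chebyshev, with probability tending to $1$ we have
\[
\tr h_j^4\le g^{7/2},\qquad\tr(h_ih_j)=(c\,\delta_{ij}+o(1))\,g^2
\]
for all $i$ and $j$, where $c>0$ is a constant.

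Assume that these estimates hold. Let $h=\sum a_jh_j$ with real coefficients satisfying $\sum a_j^2=1$, and let $x_1,\ldots,x_g$ be its eigenvalues. Uniformly in $(a_j)$ we have
\[
\sum x_i=O(g),\qquad\sum x_i^2\asymp g^2,\qquad\sum x_i^4=O(g^{7/2}).
\]
H\"older's inequality gives
\[
\sum|x_i|\ge\Bigl(\sum x_i^2\Bigr)^{3/2}\Bigl(\sum x_i^4\Bigr)^{-1/2}\gg g^{5/4}.
\]
So the positive eigenvalues have sum $\gg g^{5/4}$, and by the Cauchy--Schwarz inequality their number is $\gg g^{1/2}$. For large $g$ the $h_j$ are therefore linearly independent and $\iota(K)\ge2r^44^r$, so Theorem \ref{A} applies.
\end{proof}

\end{document}
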